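# The Alt–Phillips problem for negative powers: regularity in three dimensions and singular minimizers

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every exponent γ ∈ (−2,0) we prove that minimizing free boundaries in ℝ³ are smooth and that entire stable solutions in ℝ³ are one-dimensional. We also construct singular minimizers in a dimension independent of γ. The main new tool is a Hessian inequality for entire solutions, valid in all dimensions and for all γ ∈ (−2,2).

## 1. Introduction

De Silva and Savin [DS1] introduced the functional $\int |\nabla u|^2+u^\gamma\chi_{\{u>0\}}$, $u\ge0$, for $\gamma\in(-2,0)$. It interpolates between the Bernoulli problem ($\gamma=0$) and minimal surfaces ($\gamma\to-2$). Put $\beta=2/(2-\gamma)$, $s=\beta\gamma\in(-1,0)$ and $w=\beta u^{1/\beta}$. The energy becomes
$$J(w)=\int_\Omega w^s(|\nabla w|^2+1),\qquad \Omega=\{w>0\},\quad \Gamma=\partial\Omega .$$
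In $\Omega$ we write
$$p=\nabla w,\quad T=\nabla^2w,\quad t=\tfrac12(1-|p|^2),\quad M=t/w,\quad \phi=1-t,\quad A=|T|^2+sM^2,$$
and we set $D=2+s$. The Euler–Lagrange equation is
$$\Delta w=sM\quad\text{in }\Omega. \tag{1}$$

A solution is *classical* if $\Omega$ is a smooth domain, $w$ is smooth up to $\Gamma$, and $|p|=1$ on $\Gamma$. It is *stable* if
$$Q(f):=\int_\Omega w^s\big(\phi^2|\nabla f|^2-\phi Af^2\big)\ge0$$
for all compactly supported Lipschitz $f$. This is the second variation of $J$ in the direction $\phi f$. Where $p\neq0$ it agrees with the form computed in [CT] (see Lemma 4). A *(stable) classical cone* is a 1-homogeneous function with these properties in $\mathbb R^n\setminus\{0\}$.

Let $n^*(\gamma)$ be the least dimension with a nonzero minimizing cone not of the form $(x\cdot e)_+$.

### Previous results

- For general $\gamma\in(-2,0)$, the known bound is $n^*\ge3$ [DS1].
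- Compactness arguments give $n^*\ge8$ near $\gamma=-2$ and $n^*\ge5$ near $\gamma=0$, in non-explicit neighbourhoods [DS2].
- Carducci and Tortone [CT] ruled out axially symmetric cones for $n\le6$. They state the general classification as open for $n\ge3$.
- Fernández-Real [FR] settled $n=3$ for $0<\gamma\le2/3$.
- For $\gamma=0$ one has $n^*=7$ [CJK, JS, OAI, DJ], and entire stable solutions are one-dimensional for $n\le6$ [CFFS, FS, LZ].

I know of no earlier singular minimizer with $\gamma<0$.

### New results

**Theorem 1.** *Let $\gamma\in(-2,0)$.*

*(a) Every nonzero stable classical cone in $\mathbb R^3$ is $(x\cdot e)_+$ for a unit vector $e$.*

*(b) Free boundaries of minimizers are smooth in $\mathbb R^3$. In $\mathbb R^n$ their singular set has dimension at most $n-4$.*

*(c) Every stable classical solution in all of $\mathbb R^3$ is one-dimensional: each component of $\Omega$ is a half-space on which $w$ is affine.*

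**Theorem 2.** *There is an absolute constant $k_0$ such that, for all $\gamma\in(-2,0)$ and $k\ge k_0$, there is a minimizing cone in $\mathbb R^k\times\mathbb R^k$ with free boundary $\{|x''|=\tan\theta_0\,|x'|\}$, for some $\theta_0\in(0,\pi/2)$.*

Thus $4\le n^*(\gamma)\le 2k_0$ throughout the negative range. I do not determine $n^*(\gamma)$, which I expect to be 7 or 8, and $k_0$ is not optimized.

**Theorem 3.** *Let $s>-1$, that is, $\gamma\in(-2,2)$. If $w\ge0$ is 1-Lipschitz in $\mathbb R^n$ and solves (1), then*
$$B:=T+MI\ge0\quad\text{in }\Omega .$$

No boundary condition or stability is assumed in Theorem 3. At smooth points of $\Gamma$ it bounds the principal curvatures of the zero set below in terms of its mean curvature: $\kappa_i\ge -H/(1+s)$. For cones in $\mathbb R^3$ with $\gamma>0$ it corresponds to the pinching estimate of [FR].

### Results used

**(F1)** An entire classical solution is a viscosity solution in the sense of [DS1]. Hence $w$ is comparable to $\operatorname{dist}(\cdot,\{w=0\})$, $|p|$ is bounded, and $\Omega\ne\mathbb R^n$ [DS1, Lemma 4.3, Remark 4.7].

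**(F2)** One has $n^*\ge3$, and minimizers are classical outside a closed set of dimension at most $n-n^*$, which is empty if $n<n^*$ [DS1, §6], [CT, Theorem 1.1].

**(F3)** Minimizing classical cones satisfy $\int w^s(|T|^2-|\nabla|p||^2)\eta^2\le\int w^s|p|^2|\nabla\eta|^2$ for $\eta\in C_c^\infty(\mathbb R^n\setminus\{0\})$ [CT, Theorem 1.3].

**(F4)** Suppose $w$ solves (1), $\Omega$ and $w|_{\overline\Omega}$ are $C^{1,\kappa}$ with $\kappa>-s$, and $w^st\to0$ at $\Gamma$. Then $w$ is classical [CT, Proposition 2.2].

Outside Section 3, $s\in(-1,0)$. Integrals involving $w$ are taken over its positivity set.

## 2. Preliminaries

Let $\mathcal L=\Delta+\frac sw\,p\cdot\nabla$. Differentiating (1) gives, for any fixed vector $e$,
$$\nabla t=-Tp,\qquad w\nabla M=-Bp,\qquad \mathcal Lp=-\frac{sM}{w}p,\qquad \mathcal Lt=-|T|^2+\frac{sM}{w}|p|^2, \tag{2}$$
$$\mathcal LT_{ee}=-\frac sw\big(Te\cdot Be+2p_eM_e\big),\qquad \operatorname{div}(w^{s+2}\nabla M)=-w^{s+1}A. \tag{3}$$
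The linearized operator $L=\mathcal L+sM/w$ therefore satisfies $Lp=0$ and $L\phi=A$.

For a classical solution, $M$ is smooth up to $\Gamma$. So $Tp=-Mp$ on $\Gamma$, and the zero set has mean curvature $H=(1+s)M$. Integrations by parts are performed on $\{w>\varepsilon\}$, with $\varepsilon\to0$.

**Lemma 4.** *Let $w$ be classical, and let $\Phi$ be a vector of constant linear combinations of $p_1,\dots,p_n,\phi$. Put $K_\Phi=|\Phi|^2|\nabla(\Phi/|\Phi|)|^2$, with $K_\Phi=0$ where $\Phi=0$. Then*
$$Q(\eta|\Phi|/\phi)=\int w^s\big(|\Phi|^2|\nabla\eta|^2-(K_\Phi+\Phi\cdot L\Phi)\eta^2\big).$$

*Proof.* The function $\Psi=\Phi/\phi$ satisfies $\operatorname{div}(w^s\phi^2\nabla\Psi)=w^s(\phi L\Phi-A\Phi)$. Also $p\cdot\nabla\Psi=O(w)$, because $Tp=-Mp$ on $\Gamma$. Multiply by $\eta^2\Psi$ and integrate. The boundary term is $O(\varepsilon^{1+s})$, and $\phi^2(|\nabla\Psi|^2-|\nabla|\Psi||^2)=K_\Phi$. ∎

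On a classical cone $p\ne0$. Taking $\Phi=p$ shows that there the inequality in (F3) is equivalent to stability.

**Lemma 5.** *Entire classical solutions, and classical cones in $\mathbb R^3$, satisfy $|p|\le1$.*

*Proof.* We use Modica's function $P=|\nabla u|^2-u^\gamma=w^s(|p|^2-1)$, which vanishes on the smooth part of $\Gamma$. One has $\nabla P=2(\nabla^2u-\Delta u\,I)\nabla u$ and $\Delta P=2|\nabla^2u|^2-2(\Delta u)^2$. With $\nu=p/|p|$,
$$|\nabla^2u|^2\ge(\Delta u)^2+2\Delta u\,(u_{\nu\nu}-\Delta u).$$
Hence, on $\{P>0\}$,
$$\mathcal AP:=\Delta P+\frac{|s|}{w|p|^2}\,p\cdot\nabla P\ge0 .$$

For a cone, $P$ is homogeneous of degree $s$. At a positive maximum on $S^2$ we would have $\Delta P\le s(s+1)P<0$ and $p\cdot\nabla P=swP<0$, a contradiction.

For an entire solution put $\kappa=(1+s)/2$, $d=1-|x|^2$ and $h=d^s+d^{s-\kappa}w^\kappa$ in the unit ball. Where $|p|\ge1$ we have $\mathcal Aw^\kappa\le-\kappa^2w^{\kappa-2}$. If also $w\le d$, then by (F1)
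$$\mathcal Ah\le d^{s-1}w^{-1}\big(C-\kappa^2(d/w)^{1-\kappa}\big).$$
This is negative where $w\le cd$, for a small $c$. Where $w\ge cd$, (F1) gives $P\le C_1d^s$. So $P-C_1h$ has no positive maximum, and $P\le C_1h$. Rescaling gives $P(x)\le CR^s$ for all large $R$. ∎

## 3. Proof of Theorem 3

We repeatedly use translations and the scaling $w(rx)/r$.

**Lemma 6.** *Under the hypotheses of Theorem 3, $w^2|T|^2+w|\nabla t|\le Ct$ in $\Omega$.*

*Proof.* Assume $w(0)=1$. Then $\frac12\le w\le\frac32$ in $B_{1/2}$, and all derivatives of $w$ are bounded in $B_{1/3}$.

By (2), $t\ge0$ solves $\mathcal Lt-s|p|^2w^{-2}t=-|T|^2$. The weak Harnack inequality gives $\int_{B_{1/4}}t\le Ct(0)$. Testing with a cutoff then gives $\int_{B_{1/5}}|T|^2\le Ct(0)$.

By (2) and (3), $f=|T|^2+t^2$ satisfies $\mathcal Lf\ge-Cf$. Hence $|T|^2\le Ct(0)$ in $B_{1/6}$. The Harnack and gradient estimates for the equation of $t$ now give $|\nabla t(0)|\le Ct(0)$. ∎

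In particular, if $t$ vanishes at one point of a component of $\Omega$, then $t$ and $T$ vanish on that component. The component is then a half-space on which $w$ is affine.

We now run a matrix maximum principle in the style of Hamilton. Let $G=I-p\otimes p$. For a unit vector $e$ put $E=G_{ee}=1-p_e^2$. Then $2t\le E$, $|Ge|^2\le E$ and $e=p_ep+Ge$. At a point where $w=1$, Lemma 6 therefore gives
$$|T_{ee}|\le CE,\qquad |Te|\le C(E+|T|^2). \tag{4}$$

On $\{t>0\}$, let $Z(x)$ be the least number $Z\ge0$ with $wB+ZG\ge0$. It is continuous and scale invariant, and it is bounded by (4). Suppose that $Z^*=\sup Z>0$.

Given a small $\varepsilon$, normalize so that $w(0)=1$ and $Z(0)>Z^*-\varepsilon/4$. Then $Z-\varepsilon|x|^2$ has an interior maximum in $B_{1/2}$. Recentering and rescaling there, we obtain a smooth function $\zeta$ and a unit vector $e$ such that:

- $w(0)=1$, $\zeta_0:=\zeta(0)\ge Z^*/2$, and $|\nabla\zeta|+|\nabla^2\zeta|\le C\varepsilon$;
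- $wB+\zeta G\ge0$ near $0$, and $Be=-\zeta_0Ge$ at $0$.

Let $N=wB+\zeta_0G$. At $0$ we have $M=t$, $B_{ee}=-\zeta_0E$ and $M_e=2\zeta_0tp_e$. Write $T_{eep}=\nabla^3w(e,e,p)$. Using (2) and (3), at $0$,
$$\begin{aligned}
\mathcal LN_{ee}&=-|T|^2-(s+2\zeta_0)|Te|^2-s\zeta_0(E|p|^2+2tp_e^2)+2T_{eep},\\
p\cdot\nabla N_{ee}&=T_{eep}+|p|^2T_{ee}-T_{pp}-2\zeta_0p_eT_{ep},\\
(\partial_eN)(e,p)&=T_{eep}-\zeta_0(|p|^2T_{ee}+p_eT_{ep}),\\
N(p,p)&=T_{pp}+(1+2\zeta_0)t|p|^2 .
\end{aligned}$$
Take $\xi(x)=e-(x\cdot e)\,p(0)$. Since $Ne=0$ at $0$, the value of $(\mathcal L+2p\cdot\nabla)\big(N(\xi,\xi)\big)$ there is the sum of these four lines with coefficients $1,2,-4,2$. The third derivatives cancel, and the sum equals
$$-|T|^2-(s+2\zeta_0)|Te|^2-\zeta_0\big[(2+s+4\zeta_0)E|p|^2+2stp_e^2\big].$$
Since $2tp_e^2\le E|p|^2$ and $s>-1$, this is at most $-c(|T|^2+\zeta_0E|p|^2)$.

Moreover $|T|\ge-T_{ee}=t+\zeta_0E$, so $|T|\ge\frac14$ if $|p|^2\le\frac12$. Hence the sum is at most $-c'(|T|^2+E)$, with $c'>0$ independent of $\varepsilon$.

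The same operator applied to $(\zeta-\zeta_0)G(\xi,\xi)$ gives $O(\varepsilon)(E+|Te|)$ at $0$. By (4) this is $O(\varepsilon)(E+|T|^2)$. For small $\varepsilon$ the total is negative. This is impossible, because $(wB+\zeta G)(\xi,\xi)$ has a local minimum at $0$. So $Z\equiv0$. ∎

Since $\operatorname{tr}B=(n+s)M$, Theorem 3 and (2) give
$$|T|\le CM,\qquad p\cdot\nabla M\le0. \tag{5}$$

## 4. Stable cones: proof of Theorem 1(a) and (b)

As in [CJK], we play stability against the Gauss–Bonnet formula. Theorem 3, which applies by Lemma 5, supplies the signs needed to handle the singular weight.

Let $g=w|_{S^2}$ and let $\Sigma$ be a component of $\{g>0\}$. In this section derivatives are spherical and integrals are over $\Sigma$. We have
$$\Delta g=sM-2g,\qquad q:=|\nabla g|^2=1-2t-g^2 .$$
The geodesic curvature of $\partial\Sigma$ with respect to $\Sigma$ is $-(1+s)M\le0$.

**The case $\chi(\Sigma)>0$.** The complement of $\Sigma$ is empty or a convex disc. So $\Sigma$ contains a hemisphere, say $\{x_3>0\}$. Green's formula gives
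$$0\ge s\int_{\{x_3>0\}}x_3M=\int_{\{x_3=0\}}g\ge0 .$$
Hence $M=0$ there and $g=0$ on the equator. So $\Sigma$ is this hemisphere and $g=x_3$ on it.

It remains to exclude $\chi(\Sigma)\le0$.

**Step 1: algebra.** The restriction $\mathsf B=\nabla^2g+(g+M)I$ of $B$ to $TS^2$ is nonnegative and has trace $DM$. Also $\mathsf B\nabla g=-g\nabla M$. Put
$$z=-\nabla g\cdot\nabla M\ge0,\qquad\delta=q\det\mathsf B\ge0 .$$
Cayley–Hamilton gives $g^2|\nabla M|^2=Dtz-\delta$. Since $Dt\le1$, we get
$$\delta\le Dtz,\qquad \mathcal G:=z-g^2|\nabla M|^2=(1-Dt)z+\delta\ge0. \tag{6}$$
We also record
$$\tfrac12\nabla q\cdot\nabla g=gz-(M+g)q,\qquad \det\nabla^2g=\det\mathsf B-(1+s)M^2-st+g^2 .$$

**Step 2: Gauss–Bonnet.** Let $\mathcal I=\int_{\partial\Sigma}M$. Apply the divergence theorem to the three fields
$$q(\nabla^2g-\Delta g\,I)\nabla g,\qquad gq\nabla g,\qquad -Mq\nabla g .$$
The first has divergence $q^2-4q\det\nabla^2g$. We obtain
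$$\begin{aligned}
(1+s)\mathcal I&=\int q^2-4g^2q-4\delta+4(1+s)qM^2+4stq,\\
0&=\int q^2-4g^2q+2g^2z-(2-s)tq,\\
\mathcal I&=\int(q-2t)z+(2-s)qM^2+4tq .
\end{aligned}$$
Add these with coefficients $-(2-s)$, $2-s$ and $4(1+s)$:
$$(1+s)D\,\mathcal I=\int\big[4(1+s)(1-4t)-6sg^2\big]z+4(2-s)\delta+3D^2tq .$$
Using $g^2\le1-2t$ and $\delta\le Dtz$,
$$6\mathcal G-\big[4(1+s)(1-4t)-6sg^2\big]z-4(2-s)\delta\ \ge\ 2(1+s)(1+2st)z\ \ge\ 0 .$$
Gauss–Bonnet gives $|\Sigma|=2\pi\chi(\Sigma)+(1+s)\mathcal I\le(1+s)\mathcal I$. Therefore
$$|\Sigma|\le\int\frac6D\,\mathcal G+3Dt(1-2t). \tag{7}$$

**Step 3: stability.** Test $Q$ with functions of $|x|$ on the cone over $\Sigma$. The sharp one-dimensional Hardy inequality gives
$$\int g^s\phi A\le\frac{(1+s)^2}4\int g^s\phi^2.$$
On the sphere, the second identity in (3) reads $A=D(t+z)-g\Delta M$. Integrating by parts and using $\phi\le1$,
$$\int g^s\big(\mathcal G+Dt(1-t)\big)\le\frac{(1+s)^2}4\int g^s. \tag{8}$$

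Integrating $\operatorname{div}(g^{1+s}\nabla g)$ and $\operatorname{div}(g\nabla g)$ gives
$$(1+s)\int g^s=(3+s)\int g^D+D\int g^st,\qquad 3\int g^2\le|\Sigma| .$$
Since $g^D\le\frac D2g^2-\frac s2$, we have $\int g^D\le\frac{1-s}3|\Sigma|$. So the right side of (8) is at most
$$\frac{1-s^2}4|\Sigma|+\frac D4\int g^st .$$
Insert (7), and use $3(1-s^2)\le2D$, $\mathcal G\ge0$ and $g^s\ge1$. The result is
$$\int g^s\big(\mathcal G+Dt(1-t)\big)\le\int g^s\big(\mathcal G+Dt(1-\tfrac32t)\big).$$
Thus $t\equiv0$ and $\Sigma$ is a hemisphere, contradicting $\chi(\Sigma)\le0$.

Every component is therefore a hemisphere. There is only one, because $|x\cdot e|$ is not classical. This proves (a).

By (F2) and (F3), minimizing cones in $\mathbb R^3$ are stable classical cones. So $n^*\ge4$, and (b) follows from (F2). ∎

## 5. Entire stable solutions: proof of Theorem 1(c)

Let $\mathcal S$ be the class of stable classical solutions in $\mathbb R^3$. Its members are 1-Lipschitz and satisfy (5). Constants depend only on $s$ and on the exponents displayed. For $\sigma>-1$ and compactly supported Lipschitz $F$, equation (1) gives
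$$\int w^\sigma\big((1+\sigma)|p|^2+st\big)F=-\int w^{1+\sigma}p\cdot\nabla F. \tag{9}$$
For $\sigma=s$ the bracket equals $1+s-Dt$. Define
$$\mathcal E(x,r)=r^{-1-s}\int_{B_r(x)}w^sM^2,\qquad\mathcal E(r)=\mathcal E(0,r).$$

**Lemma 7.** *If $w\in\mathcal S$ and $\sigma\in(-1,s]$, then $\mathcal E(x,r)\le C$ and $\int_{B_r(x)}w^\sigma\le Cr^{3+\sigma}$.*

*Proof.* Let $h$ be the trace of $T$ on $p^\perp$. Then $h^2\le2K_p$ and $B(p,p)=|p|^2((1+s)M-h)$. With $\sigma=s$ and $F=M^2\eta^2$, (9) becomes
$$\int w^s\big((1+s)|p|^2+|s|t\big)M^2\eta^2=2\int w^sM\eta\big(|p|^2h\eta+t\,p\cdot\nabla\eta\big).$$
The bracket on the left is bounded below, since $|p|^2+2t=1$. Lemma 4 with $\Phi=p$ then gives
$$\int w^sM^2\eta^2\le C\int w^s|\nabla\eta|^2. \tag{10}$$

Take $x=0$ and $r=1$. The lemma is trivial if $w(0)\ge2$. Otherwise let $\eta$ be a cutoff in $B_2$. Then (9) with $F=\eta^2$ gives
$$\int w^\sigma\eta^2\le C+C\int w^{1+\sigma}M\eta^2\le C+C\Big(\int w^sM^2\eta^4\Big)^{1/2}.$$
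The case $\sigma=s$, together with (10) applied to $\eta^2$, bounds $\int w^sM^2\eta^4$. Both claims follow. ∎

Consequently, if $w_k\in\mathcal S$ and $w_k(0)$ is bounded, a subsequence converges locally uniformly to a 1-Lipschitz solution $w_\infty$ of (1). The convergence is smooth in $\Omega_\infty=\{w_\infty>0\}$, where $w_\infty$ is analytic. The limit satisfies $\mathcal E\le C$. The bound for $\sigma<s$ shows that $w_k^s\chi_{\Omega_k}\to w_\infty^s\chi_{\Omega_\infty}$ in $L^1_{\rm loc}$.

The next proof uses projected Jacobi fields and a splitting argument, ideas which appear for the Bernoulli problem in [FS, LZ].

**Lemma 8.** *There is $b_0\in(0,1)$ with the following property. Let $w\in\mathcal S$, let $\Pi$ be the orthogonal projection onto a plane, and let $b$ be a vector in that plane with $|b|\le b_0$. Put $\Phi=\Pi p-b\phi$. Then*
$$\mathcal E(r)\le Cr^{-3-s}\Big(\int_{B_{12r}}w^st^2+\int_{B_{12r}\cap\{w\ge2r\}}w^s|\Phi|^2\Big).$$

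*Proof.* Take $r=1$ and a cutoff $\eta$ in $B_2$ that equals 1 on $B_1$.

*Step 1.* Testing the second identity in (3) with $M\eta^2$ gives
$$\int w^{s+2}|\nabla(M\eta)|^2=\int w^s(t^2|\nabla\eta|^2+tA\eta^2).$$
Combine this with (9) for $\sigma=s$ and $F=(M\eta)^2$, and with $|A|\le CM^2$. We get
$$\int w^sM^2\eta^2\le C\int_{B_2}w^st^2+C\int w^stM^2\eta^2 .$$
For a small fixed $\tau>0$ the part of the last integral over $\{t<\tau\}$ is absorbed. Its part over $\{\eta\le w\|\nabla\eta\|_\infty\}$ is at most $C\int_{B_2}w^st^2$. Let $X$ be the remaining set.

*Step 2.* We claim that if $b_0$ is small and $t(x)\ge\tau$, then
$$\int_{B_{w(x)/10}(x)}w^sK_\Phi\ge c\,w(x)^{1+s}.$$
If not, normalize $x=0$ and $w(0)=1$, and pass to a limit with $b\to0$. In the limit, $\Pi p$ has locally constant direction wherever it is nonzero in $B_{1/10}$. So some directional derivative $p_e$ vanishes on an open subset of $B_{1/10}$. By analyticity it vanishes on the component of $\Omega_\infty$ containing $0$.

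That component is then invariant in the direction $e$, and $M(0)\ge\tau$. Hence $\int_{B_R}w^sM^2\ge cR$ for large $R$. Since $1+s<1$, this contradicts $\mathcal E\le C$. The claim follows.

For $x\in X$ we have $\eta\ge\frac9{10}\eta(x)$ on $B_{w(x)/10}(x)$. Also $w^sM^2\le w^{s-2}$. The claim, Fubini's theorem and Lemma 4 (with $L\Phi=-bA$) give
$$\int_Xw^sM^2\eta^2\le C\int w^sK_\Phi\eta^2\le C\int_{B_2}w^s|\Phi|^2+C|b|\int w^sM^2\eta^2 .$$
After decreasing $b_0$ we obtain $\mathcal E(1)\le C\int_{B_2}w^s(t^2+|\Phi|^2)$.

*Step 3.* Let $\rho$ be a smooth nonincreasing function, equal to 1 on $(-\infty,2]$ and to 0 on $[4,\infty)$. Put $\psi=\rho(|x|-2w)\rho(w)$. It is supported in $\overline B_{12}$ and equals 1 on $B_2\cap\{w\le2\}$.

Since $p\cdot\nabla(|x|-2w)\le0$ when $|p|\ge\frac12$, we have
$$-p\cdot\nabla\psi\le Ct^2+C\chi_{\{w\ge2\}}.$$
Apply (9) with $\sigma=s$ and $F=|\Phi|^2\psi$. Using $|\Phi|\le2$ and $w|\nabla\Phi|\le Ct$,
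$$\int w^s|\Phi|^2\psi\le C\int w^st|\Phi|\psi+C\int_{B_{12}}w^st^2+C\int_{B_{12}\cap\{w\ge2\}}w^s|\Phi|^2 .$$
Young's inequality finishes the proof. ∎

**Lemma 9.** *For $\kappa\in(0,1)$ there is $\varepsilon_0>0$ with the following property. If $w\in\mathcal S$, $0\in\Gamma$ and $\mathcal E(R)\le\varepsilon_0$, then $\mathcal E(r)\le C(r/R)^{2\kappa}$ for all $r\le R$.*

*Proof.* By iteration it suffices to show that $\mathcal E(\theta)\le\theta^{2\kappa}\mathcal E(1)$ whenever $\mathcal E(1)$ is small, for a fixed small $\theta$. Suppose this fails along $w_k\to w_\infty$, with $\mathcal E_k(1)=\varepsilon_k^2\to0$.

Each component $U$ of $\Omega_\infty$ that meets $B_1$ has $t\equiv0$. So it is a half-space on which $w_\infty=\ell$ is affine. There are at most two such components, and if there are two their gradients are opposite.

By Lemma 6, (3) and (5), a subsequence of $M_k/\varepsilon_k$ converges locally uniformly in $U\cap B_1$ to a function $m$ with
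$$\operatorname{div}(\ell^{s+2}\nabla m)=0,\qquad\int_{U\cap B_1}\ell^sm^2\le1 .$$
Cutting off at height $\ell\sim\delta$ costs at most $C\int_{\{\ell<2\delta\}}\ell^sm^2$ in weighted energy, and this tends to 0. So $m$ is a finite-energy weak solution up to $\partial U$. The standard local boundedness estimate for the weight $\ell^{s+2}$ [STV] gives $m\le C$ in $U\cap B_{1/2}$.

Thus, for each $\delta>0$ and large $k$, we have $M_k\le C\varepsilon_k$ on $B_{12\theta}\cap\{w_k\ge\delta\}$. The set $\{w_k<\delta\}$ contributes at most $\delta^2\varepsilon_k^2$ to $\int_{B_1} w_k^st_k^2$. Therefore
$$\limsup_k\varepsilon_k^{-2}\int_{B_{12\theta}}w_k^st_k^2\le C\theta^{5+s}.$$

The set $\overline B_{12\theta}\cap\{w_\infty\ge\theta\}$ has at most two pieces, both convex. By (5), on them $p_k/\phi_k$ is within $C\theta\varepsilon_k$ of constant vectors $a_k^\pm$ that converge to opposite unit vectors. If a piece is missing, choose the corresponding vector so that this convergence holds.

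Let $\Pi_k$ be the projection along $a_k^+-a_k^-$, and put $b_k=\Pi_ka_k^+=\Pi_ka_k^-$. Then $b_k\to0$, and $|\Phi_k|\le C\theta\varepsilon_k$ on $B_{12\theta}\cap\{w_k\ge2\theta\}$. Lemma 8 gives $\limsup\varepsilon_k^{-2}\mathcal E_k(\theta)\le C\theta^2$, with $C$ independent of $\theta$. This is a contradiction once $C\theta^2<\theta^{2\kappa}$. ∎

**Proof of Theorem 1(c).** By (F1) we may assume $0\in\Gamma$. Fix $\kappa\in(-s,1)$.

*The blow-down is a cone.* The field $w^s[(1+|p|^2)x-2(x\cdot p-w)p]$ has divergence $(3+s)w^s(1+|p|^2)$ and no flux through $\Gamma$. This gives Weiss's formula
$$\frac d{dr}\Big(r^{-3-s}\!\int_{B_r}\!w^s(1+|p|^2)-\frac2Dr^{-4-s}\!\int_{\partial B_r}\!w^D\Big)=2r^{-5-s}\!\int_{\partial B_r}\!w^s(x\cdot p-w)^2 .$$
The quantity in parentheses is bounded by Lemma 7. So, along some $R_k\to\infty$, the functions $w_k=w(R_k\,\cdot)/R_k$ converge to a 1-homogeneous function $w_\infty$. We may assume that $w_k^sM_k^2\,dx$ converges to a Radon measure $\mu$.

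*An estimate near the free boundary.* Along a unit segment of any ray in $\partial\Omega_\infty$ we can centre about $1/(10r)$ disjoint balls of radius $4r$. For small $r$, one of them satisfies $\mu(\overline B_{4r}(x_0))\le Cr<\varepsilon_0r^{1+s}$. For large $k$, Lemma 9 then applies at scale $r$ at every point of $\Gamma_k\cap B_{3r}(x_0)$.

If $x\in\Gamma_k$ is nearest to $y\in\Omega_k$, then (F1) and Lemma 6 give $t_k(y)^2\le C\mathcal E_k(x,2|x-y|)$. Pass to the limit and use homogeneity. Near every nonzero point of $\partial\Omega_\infty$ we obtain
$$t\le C'w_\infty^\kappa,\qquad|T|\le C'w_\infty^{\kappa-1}, \tag{11}$$
with $C'$ depending on the point.

*Regularity of the cone.* Let $x_0$ be such a point. Near it $|p|\ge\frac12$, so following gradient lines gives $\sup_{B_r(x_0)}w_\infty\ge r/2$ for small $r$. By (11), every blow-up at $x_0$ has $t\equiv0$. Near the origin such a blow-up therefore equals $(x\cdot e)_+$ or $|x\cdot e|$.

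After translating $x_0$ to $0$ and dilating, we may assume that $w_\infty$ is as close as we like to one of these functions in $B_1$, and that $C'$ is as small as we like. Each point of $\Omega_\infty\cap B_{1/2}$ is joined to $\{w_\infty\ge\frac18\}\cap B_{3/4}$ by a gradient line, along which $p$ changes by $O(C')$. So $\Omega_\infty\cap B_{1/2}$ splits into disjoint open sets $\Omega^\pm$ on which $|p\mp e|<\frac1{10}$.

Each function $w_\infty\chi_{\Omega^\pm}$ is monotone in a cone of directions. Hence each of $\Omega^\pm$ whose boundary contains $x_0$ is a Lipschitz epigraph near $x_0$. By (11), the domain and the function on it are $C^{1,\kappa}$ up to the boundary, and $w_\infty^st\to0$. By (F4) they are smooth.

*Classification of the cone.* Suppose both sheets pass through some $x_0$. Their mean curvatures $H^\pm=(1+s)M^\pm$ are nonnegative, while tangency forces $H^++H^-\le0$ at $x_0$. So $M^\pm(x_0)=0$. By (5), $M$ vanishes along the gradient lines leaving $x_0$. Lemma 6 then gives $w_\infty=|x\cdot e|$.

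Otherwise $w_\infty$ is a classical cone. The inequality in (F3) holds for $w_k$ by Lemma 4 and passes to the limit, so $w_\infty$ is stable. By (a), it is $0$ or $(x\cdot e)_+$.

*Conclusion.* In all cases $t=0$ and $p=\pm e$ in $\Omega_\infty$. Lemma 8, with $b=0$ and $\Pi$ the projection along $e$, gives $\mathcal E(R_k)\to0$. Lemma 9 then gives $\mathcal E(r)=0$ for every $r$. So $t\equiv0$, and Lemma 6 concludes the proof. ∎

## 6. Singular minimizers: proof of Theorem 2

We construct a cone and calibrate it by a foliation of sub- and supersolutions, in the spirit of [DJ] and [DS1, Proposition 4.4].

Let $a=k-1$, $x=|x'|$, $y=|x''|$ and $x+iy=re^{i\theta}$. "Large $a$" always means larger than an absolute constant. Put
$$\mathcal N[W]=W\Big(W_{xx}+W_{yy}+\frac axW_x+\frac ayW_y\Big)+\frac s2(|\nabla W|^2-1),$$
so that (1) reads $\mathcal N[w]=0$.

### The cone

For $w=rg(\theta)$ we solve
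$$g''+2a\cot2\theta\,g'+(2a+1)g=sM,\qquad g(0)=g_0,\quad g'(0)=0,$$
on the maximal interval where $g>0$. Set $h=-g'/g$ and $V=g^s(1-g^2-g'^2)=2g^{1+s}M$. Then
$$h'=1+h^2+2a(1-h\cot2\theta)+|s|M/g,\qquad V'=4a\,g^{s+2}h\,(h\cot2\theta-1). \tag{12}$$

Suppose $V\ge0$ throughout. Then $h>0$ for $\theta>0$, $|g'|\le1$, and $h'\ge h^2+2a$ for $\theta\ge\pi/4$. So for large $a$, $g$ decreases to $0$ at some $\theta_0\le48^\circ$. Moreover $|dV/dg|\le Cg^s$ away from $\theta=0$.

Let $\mathcal U$ be the set of $g_0\in(0,1)$ for which $\inf V>0$.

- $\mathcal U$ is open, by continuous dependence and the integrability of $g^s\,dg$.
- $\mathcal U$ contains all small $g_0$. Indeed, while $V\ge V(0)$ we have $h'\ge h^2-ah/\theta+K$, where $K=|s|(1-g_0^2)/(2g_0^2)$. For large $K$ this forces $h\ge K\theta/(a+1)>\tan2\theta$ and blow-up of $h$ before $\pi/8$. So $V$ keeps increasing.
- $\mathcal U$ contains no $g_0$ near 1. For $g_0=1$ we have $h'(0)=\frac{2a+1}{a+1}<2$, so $V$ becomes negative.

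Take $g_0=\sup\mathcal U$. Then $V\ge0$ and $\inf V=0$. At an interior zero of $V$ we would have $h\cot2\theta=1$ and $h'=1+h^2$, and then (12) gives $V''<0$, which is impossible. Hence $V\to0$ at $\theta_0$, and $V\le Cg^{1+s}$. So $M$ and $g''$ are bounded, and $g'(\theta_0)=-1$.

On $(0,48^\circ]$ the function $h_0=\tan(9\theta/5)$ is bounded and satisfies $1-h_0\cot2\theta\ge\frac1{10}$. For large $a$ it is therefore a strict subsolution of the first equation in (12), and $h'(0)>9/5$. Thus
$$h\ge\tan(9\theta/5). \tag{13}$$

Put $\lambda=w_x/x$, $\nu=-w_y/y$ and $\mu=-(w_{xx}+w_{yy})$. Equation (1) says $\mu=a(\lambda-\nu)-sM$. On $r=1$ we have $\lambda=g(1+h\tan\theta)>0$ and $\nu=g(h\cot\theta-1)$. By (13),
$$\nu/\lambda\ge\tan(4\theta/5)/\tan\theta\ge\tfrac12 .$$
Also $\lambda'=(\lambda+\mu)\tan\theta$, $\nu'=(\mu-\nu)\cot\theta$ and $M'=h(M-\mu)$. So $\mu'>0$ at any zero of $\mu$. Since $\mu(0)=\nu(0)>0$, we get $\mu>0$.

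### Supersolutions

Let $S=\sin^2\theta_0<0.56$. For $\tau\ge0$ define
$$X=(x^4+\tau)^{1/4},\quad\eta=x/X,\quad\epsilon=1-\eta^6,\quad c=(1-S\epsilon)^{-1/2},\quad W^\tau=c(x)\,w(X,y).$$
Then $W^0=w$, $\partial_\tau W^\tau>0$ where $W^\tau>0$, and $W^\tau\to\infty$ as $\tau\to\infty$. Evaluating $w$ and its derivatives at $(X,y)$,
$$\begin{aligned}
c^{-2}\mathcal N[W^\tau]={}&-\epsilon ww_{xx}+\frac s2\epsilon(S-w_x^2)+\big[3\eta^2(1-\eta^4)-a(1-\eta^2)\big]w\lambda\\
&+D\frac{c'}c\eta^3ww_x+w^2\Big(\frac{c''}c+\frac{ac'}{xc}+\frac s2\frac{c'^2}{c^2}\Big).
\end{aligned}$$
We have $c'=-3S\tau c^3x^5X^{-10}\le0$ and $|xc''|\le C|c'|$ with $C$ absolute. So the second line is nonpositive for large $a$.

For the first line, note that $-w_{xx}=\mu\sin^2\theta\le S\mu$ and $S-w_x^2=2SwM-(w_x^2-S|p|^2)$. Furthermore,
$$w_x^2-S|p|^2=(w_x\cos\theta_0+w_y\sin\theta_0)(w_x\cos\theta_0-w_y\sin\theta_0)\le2w\lambda .$$
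Indeed, the first factor is at most $w/r$. The second factor is positive, and it is at most $2w_x$ when the first is positive.

Finally $\mu+sM\le a\lambda/2$ and $1-\eta^2\ge\epsilon/3$. Therefore, for large $a$,
$$c^{-2}\mathcal N[W^\tau]\le\epsilon w\lambda\big[a(S/2-1/3)+4\big]\le0 .$$

### Subsolutions

Let $G(\xi)=|\xi|\,g(\frac13\arg\xi)$ for $0\le\arg\xi<3\theta_0$, and $G=0$ on the rest of the upper half-plane. Denote its partial derivatives by $G_1,G_2$. With $\zeta=x+iy=re^{i\alpha}$ and $\tau\le0$, define
$$W^\tau=G(\zeta^3+\tau)/r^2\quad\text{for }\alpha<\theta_0,$$
and $W^\tau=0$ otherwise. Again $W^0=w$.

At a point with $\arg\xi=3\theta$, (13) gives
$$\frac{3G_1}g=3\cos3\theta+h\sin3\theta\ge\frac{2\cos(6\theta/5)+\cos(24\theta/5)}{\cos(9\theta/5)}\ge2\cos57.6^\circ-1>0. \tag{14}$$
So $\partial_\tau W^\tau>0$ where $W^\tau>0$. At each point, $W^\tau=0$ for very negative $\tau$.

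Fix $\xi=\zeta^3+\tau$ with $\arg\xi=3\theta\in(0,3\theta_0)$. As $\tau$ decreases from $0$, the angle $\alpha$ decreases from $\theta$ towards $0$. Put
$$\omega=\frac{g(\theta)}{G_1\sin3\theta},\qquad j=\frac{G_2}{G_1}=\omega-\cot3\theta,$$
where the last equality is Euler's identity. Then $W=W^\tau$ satisfies
$$W/r=G_1\omega\sin3\alpha,\qquad W_x+iW_y=G_1\big[3(1+ij)e^{-2i\alpha}-2\omega\sin3\alpha\,e^{i\alpha}\big].$$
Consequently
$$\begin{aligned}
|\nabla W|^2&=G_1^2\big[9(1+j^2)-6\omega\sin6\alpha-(12j-4\omega)\omega\sin^23\alpha\big],\\
W\Big(\frac{W_x}x+\frac{W_y}y\Big)&=G_1^2\omega\Big[3j\frac{\sin3\alpha}{\sin\alpha}-3\frac{\sin3\alpha}{\cos\alpha}-4\omega\sin^23\alpha\Big].
\end{aligned}$$
By conformal invariance, $W(W_{xx}+W_{yy})-|\nabla W|^2=9G^2\Delta\log G$, which does not depend on $\alpha$. Differentiating with $\xi$ fixed,
$$\begin{aligned}
-\frac{\partial_\alpha\mathcal N[W]}{\omega G_1^2}={}&a\big[48\omega\sin2\alpha\cos^22\alpha+12(\cos2\alpha-\cot3\theta\sin2\alpha)-3\sec^2\alpha\big]\\
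&+D\big[18(\cos6\alpha-\cot3\theta\sin6\alpha)+12\omega\sin6\alpha\big].
\end{aligned}$$
Since $\cot3\theta\le\cot3\alpha$, the first bracket is at least
$$\frac{12}{4\cos^2\alpha-1}-\frac3{\cos^2\alpha}\ge1 .$$
The second bracket is bounded by an absolute constant, by (14) and $|\sin6\alpha|\le C\sin3\theta$. So $\partial_\alpha\mathcal N\le0$ for large $a$. Since $\mathcal N=0$ at $\alpha=\theta$, we conclude that $\mathcal N[W^\tau]\ge0$ for $\tau\le0$.

### Calibration

The graphs of the $W^\tau$, $\tau\in\mathbb R$, foliate $\mathbb R^{2k}\times(0,\infty)$. Let $\mathbf p(z,\ell)=\nabla W^\tau(z)$, where $\tau$ is determined by $W^\tau(z)=\ell$. Where it is positive, the family is smooth on each of $\tau\ge0$ and $\tau\le0$, with $\partial_\tau W^\tau>0$. Hence $\mathbf p$ is locally Lipschitz. We claim that
$$\big||\mathbf p|^2-1\big|\le C\ell/y, \tag{15}$$
with $C=C(a,s)$.

For $\tau\ge0$ this follows from $t+|S-w_x^2|\le Cw/X$, $|c'|\le C/X$ and $y\le2X$. For $\tau\le0$ we have $|\nabla W|^2=9g^2+g'^2+O(W/r)=1+O(g+W/r)$, and $g=G/|\xi|\le G/\operatorname{Im}\xi\le CW/y$.

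The field $\mathcal V=\ell^s(2\mathbf p,|\mathbf p|^2-1)$ has divergence $2\ell^{s-1}\mathcal N[W^\tau]$. This is nonpositive above the graph of $w$ and nonnegative below it. Define
$$\mathcal F(v)=\int_{B_R}\mathcal V(z,v)\cdot(\nabla v,-1)=\int_{B_R}v^s\big(|\nabla v|^2+1-|\nabla v-\mathbf p(z,v)|^2\big).$$

Let $v$ be a competitor of finite energy that equals $w$ near $\partial B_R$. Let $v_\varepsilon,w_\varepsilon\in H^1$ be the truncations of $v,w$ to $[\varepsilon,1/\varepsilon]$. The divergence theorem between their graphs, applied first to Lipschitz approximations of $v_\varepsilon$, gives $\mathcal F(v_\varepsilon)\ge\mathcal F(w_\varepsilon)$.

The function $1/y$ is integrable on $B_R$, so (15) yields
$$\mathcal F(v_\varepsilon)\le J(v;B_R)+C\varepsilon^{1+s}+C\varepsilon^{|s|},\qquad\mathcal F(w_\varepsilon)\to J(w;B_R).$$
Hence $J(w;B_R)\le J(v;B_R)$, and $w$ is a global minimizer. ∎

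## References

- **[CFFS]** H. Chan, X. Fernández-Real, A. Figalli, J. Serra, *Global stable solutions to the free boundary Allen–Cahn and Bernoulli problems in 3D are one-dimensional*, preprint.
- **[CJK]** L. Caffarelli, D. Jerison, C. Kenig, *Global energy minimizers for free boundary problems and full regularity in three dimensions*, Contemp. Math. 350 (2004).
- **[CT]** M. Carducci, G. Tortone, *Smoothness and stability in the Alt–Phillips problem*, arXiv:2507.10336.
- **[DJ]** D. De Silva, D. Jerison, *A singular energy minimizing free boundary*, J. Reine Angew. Math. 635 (2009).
- **[DS1]** D. De Silva, O. Savin, *The Alt–Phillips functional for negative powers*, arXiv:2203.07123.
- **[DS2]** D. De Silva, O. Savin, *Compactness estimates for minimizers of the Alt–Phillips functional of negative exponents*, arXiv:2211.00553.
- **[FR]** X. Fernández-Real, *Classification of blow-ups for the Alt–Phillips problem in three dimensions*, arXiv:2606.00538.
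- **[FS]** X. Fernández-Real, J. Serra, *The stability conjecture for the Bernoulli problem in dimension four*, arXiv:2609.05669.
- **[JS]** D. Jerison, O. Savin, *Some remarks on stability of cones for the one-phase free boundary problem*, Geom. Funct. Anal. 25 (2015).
- **[LZ]** Z. Long, J. Zhou, *Global rigidity and the Hessian energy identity for the one-phase Bernoulli problem*, arXiv:2611.22799.
- **[OAI]** OpenAI, *The critical dimension for one-phase Bernoulli minimizers*, preprint (2026), github.com/openai/math.
- **[STV]** Y. Sire, S. Terracini, S. Vita, *Liouville type theorems and regularity of solutions to degenerate or singular problems, part I: even solutions*, Comm. Partial Differential Equations 46 (2021).
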